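\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,url}
\usepackage{fullpage}

\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\proba}{\mathbf{P}}
\newcommand{\expect}{\mathbf{E}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\mods}[1]{\,(\mathrm{mod}\,{#1})}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Coalescence of the orbits of $n\mapsto n+\omega(n)$]
{Local probabilities and the coalescence of the orbits of
$n\mapsto n+\omega(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\omega(n)$ be the number of distinct prime factors of $n$. We prove
that the iterates of $n\mapsto n+\omega(n)$ eventually follow one and the
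same sequence, whatever the starting value $n\geq 2$. This solves a
problem of Erd\H os and Graham. More precisely, there is a constant
$\theta<1$ such that, for large $x$, all orbits starting in $[2,x]$ pass
through a common integer not exceeding $x+x^{\theta}$. The proof transfers
a lower bound for local probabilities in a random model to the integers,
by means of an arithmetic Kakeya set and a sieve of unbounded dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $\omega(n)$ denote the number of distinct primes dividing $n$, and let
$$
h(n)=n+\omega(n).
$$
The integer $1$ is fixed by $h$, while the orbit $n,h(n),h^2(n),\ldots$ of
any $n\geq 2$ is strictly increasing. The orbit of $2$ begins with
$$
2,\ 3,\ 4,\ 5,\ 6,\ 8,\ 9,\ 10,\ 12,\ 14,\ 16,\ 17,\ 18,\ 20,\ 22,\ 24,\
26,\ 28,\ 30,\ 33,
$$
and other small starting values soon fall into it; for instance,
$h(15)=17$ and $h^2(21)=24$.
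\par
The problem of showing that this always happens is raised in the book of
Erd\H os and Graham~\cite[p.~81]{eg} (see also~\cite[B8]{guy} and the
commentary to~\cite[Problem 413]{bloom}). The approach suggested there
uses what Erd\H os~\cite{erdos} calls a \emph{barrier}, namely an integer
$b$ such that $h(n)\leq b$ for all $n<b$. No orbit can jump over a
barrier, so it would suffice to know that there are infinitely many of
them. However, for a barrier $b>2$, the integer $b-1$ must be a prime
power, $b-2$ can have at most two prime factors, and so on, and such
conditions are beyond the reach of present sieve methods.
\par
Erd\H os, Pomerance and S\'ark\"ozy~\cite{eps} showed that $h(n)=h(n')$
has many solutions with $n\neq n'$, so that some orbits do merge. More
recently, Tao and Ter\"av\"ainen~\cite{tt} found infinitely many $n$ with
$\omega(n+k)\ll k$ for all $k\geq 1$, and Lau~\cite[Th.~1.3]{lau} found
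infinitely many $n$ with $\omega(n-k)\ll\log k$ for $1<k<n$. Any orbit
starting in $[2,n]$ comes within a bounded distance of such an $n$. Lau's
theorem therefore implies that there are only boundedly many pairwise
disjoint orbits, which is, to our knowledge, the best that was known.
\par
In this paper, we solve the problem.

\begin{theorem}\label{th-main}
For any integers $n\geq 2$ and $n'\geq 2$, there exist $i$, $j\geq 0$ such
that $h^i(n)=h^j(n')$.
\end{theorem}

This is an immediate consequence of the following quantitative statement.

\begin{theorem}\label{th-quant}
There exist effectively computable constants $\theta<1$ and $x_0$ with the
following property. For every $x\geq x_0$, there is an integer $b$ with
$$
x\leq b\leq x+x^{\theta}
$$
which belongs to the orbit of every integer $n$ with $2\leq n\leq x$.
\end{theorem}

We do not construct barriers. Instead, we construct a window of integers
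which no orbit can jump over, and inside which all incoming orbits merge.
Congruences and a sieve allow us to prescribe the values of $\omega$ in a
window up to bounded errors. The difficulty is that merging requires exact
equalities, and that we have no information on the errors: they might keep
two orbits apart in every window we try.
\par
To get around this, we consider many windows at once, around integers
$n_d$, together with multipliers $a_d$ chosen so that the products
$a_d(n_d+k)$ coincide very often. In the identity
\begin{equation}\label{eq-identity}
\omega(n_d+k)=\omega\bigl(a_d(n_d+k)\bigr)-\omega(a_d)
+\omega\bigl(\gcd(a_d,n_d+k)\bigr),
\end{equation}
only the first term on the right is unknown, and it is shared by many
windows. The last term can be prescribed by congruences, separately in
each window, and we choose it at random. There are far fewer unknowns than
windows, and it follows that \emph{no} assignment of values to the
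unknowns can prevent merging in all the windows.
\par
Several of the ingredients have a history. Dividing a system of almost
primes by suitable common factors to produce consecutive integers is the
method of Heath-Brown~\cite{hb}, building on work of Spiro, for the
equation $d(n)=d(n+1)$. Schlage-Puchta~\cite{sp} adapted it to
$\omega(n)=\omega(n+1)$, using additional congruences at primes dividing
the common factors. The coincidences that we need come from the
construction by quadratic residues of small sets containing progressions
with many differences, for which see Green and Ruzsa~\cite{gr}.
\par
Section~\ref{sec-model} contains the probabilistic argument. The windows
are constructed in Section~\ref{sec-windows}, and Theorem~\ref{th-quant}
is proved in Section~\ref{sec-proof}. The sieve estimate is proved in the
Appendix.
\par
\medskip
\par
\textbf{Notation.} We write $|X|$ for the number of elements of a finite
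set $X$, and $[a,b]$ for the set of integers between $a$ and $b$
inclusive. The letter $p$ always denotes a prime. The symbols $\ll$ and
$O(\cdot)$ have their usual meaning, with absolute implied constants
unless a subscript indicates otherwise. A polynomial
$\ell(z)=\alpha z+\beta$ with integer coefficients is called a
\emph{primitive linear form} if $\gcd(\alpha,\beta)=1$. Such a form has at
most one root modulo any prime.

\section{Local probabilities and coalescence in a random model}
\label{sec-model}

The function $\omega$ plays no role in this section. Let $L=2^{\nu}$ be a
power of $2$, which we assume throughout to be large enough; in the end it
will be an absolute constant. Put $m=21\nu$, let $Q$ be the product of the
first $m$ odd primes, and let
\begin{equation}\label{eq-param}
S=L^3,\qquad G=L^{12},\qquad U=L^{16},\qquad K=QU^2.
\end{equation}
By Chebyshev's estimates we have $\log Q\ll m\log m$, and hence
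\begin{equation}\label{eq-logk}
\log Q\leq \log K\ll(\log L)^2.
\end{equation}
\par
The model consists of $S$ layers of $2L+1$ consecutive integers each:
$$
J=\{jG+i\,\mid\, j\in[1,S],\ i\in[0,2L]\}.
$$
Note that $J\subset[1,U-1]$ and $|J|=L^3(2L+1)\leq 3L^4$. A function
$F\colon J\to[0,2L]$ defines maps
$$
F_j\colon[0,2L]\to[0,2L],\qquad F_j(i)=F(jG+i),
$$
for $j\in[1,S]$, where we think of $F_j$ as sending the $j$-th layer to
the next one. We say that $F$ is \emph{collapsing} if the composition
$F_S\circ\cdots\circ F_1$ is constant.

\begin{lemma}\label{lm-local}
Let $v\colon J\to[0,L]$ be any function, and let $(\xi(k))_{k\in J}$ be
independent random variables, uniformly distributed on $[0,L]$. Then
$F=v+\xi$ is collapsing with probability at least $1/2$.
\end{lemma}

\begin{proof}
Whatever $v$ may be, the local probability at $L$ is
$$
\proba(F(k)=L)=\frac{1}{L+1}
$$
for all $k\in J$. Hence $F_j$ sends two given distinct points to the same
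image with probability at least $(L+1)^{-2}$. The maps $F_j$ are
independent, so by conditioning successively we see that a given
$i\in[1,2L]$ and $0$ have different images under
$F_S\circ\cdots\circ F_1$ with probability at most
$$
\bigl(1-(L+1)^{-2}\bigr)^{S}\leq e^{-L/4}.
$$
The probability that $F$ is not collapsing is thus at most
$2Le^{-L/4}\leq 1/2$.
\end{proof}

In the application, $v$ will depend on $\xi$ in an unknown way, so this
lemma cannot be used directly. We will run one copy of the model along
each line of a family of lines with distinct slopes. The lines must
overlap heavily on average, but we also need an upper bound for the number
of them through any point. Let $D=[0,Q-1]$.

\begin{lemma}\label{lm-lines}
There exist integers $r_d\in[0,UQ-1]$, for $d\in D$, with the following
properties:
\par
\emph{(1)} For each $k\in[0,U]$, we have
$|\{r_d+kd\,\mid\, d\in D\}|\leq 2mQL^{-5}$.
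\par
\emph{(2)} For each $(k,s)\in\Zz^2$, there are at most $L^6$ values of
$d\in D$ with $r_d+kd=s$.
\end{lemma}

\begin{proof}
Choose the $r_d$ independently, with $r_d$ uniformly distributed among the
$U$ integers in $[0,UQ-1]$ which are congruent to $d^2$ modulo $Q$.
\par
Property (1) holds for every such choice. Indeed, the polynomial $d^2+kd$
takes $(p+1)/2$ values modulo an odd prime $p$, so the integers $r_d+kd$
lie in
$$
\prod_{p\mid Q}\frac{p+1}{2}
=\frac{Q}{2^m}\prod_{p\mid Q}\Bigl(1+\frac1p\Bigr)\leq\frac{mQ}{L^{21}}
$$
residue classes modulo $Q$. They also lie in $[0,2UQ-1]$, which contains
$2U$ members of each class.
\par
If two different $d$ satisfy $r_d+kd=s$, then $|k|<UQ$, and hence
$|s|\leq 2UQ^2$. So at most $10U^2Q^3$ pairs $(k,s)$ need to be considered
for (2). For a given pair, at most $2^m$ values of $d$ satisfy the
necessary congruence $d^2+kd\equiv s\mods{Q}$. For these, the events
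$r_d+kd=s$ are independent, and each has probability at most $1/U$. The
probability that $L^6$ or more of them occur is therefore at most
$$
\binom{2^m}{L^6}U^{-L^6}\leq\Bigl(\frac{e2^m}{L^6U}\Bigr)^{L^6}
=\Bigl(\frac{e}{L}\Bigr)^{L^6}.
$$
By~(\ref{eq-logk}) we have $10U^2Q^3(e/L)^{L^6}<1$, so some choice
satisfies (2).
\end{proof}

We fix such integers $r_d$. For $d\in D$, $k\in\Zz$ and $I\subset\Zz$, we
write
$$
\pi_d(k)=(k,r_d+kd)\in\Zz^2,\qquad
\Vc(I)=\{\pi_d(k)\,\mid\, d\in D,\ k\in I\}.
$$
We can now choose the perturbations once and for all, before the unknown
function is revealed.

\begin{proposition}\label{pr-offsets}
Let $w_d\in[0,L/2]$ be given for $d\in D$. There exist functions
$\xi_d\colon J\to[0,L]$, for $d\in D$, with the following property: for
every function $c\colon\Vc(J)\to[0,L/2]$, there is some $d\in D$ for which
\begin{equation}\label{eq-fd}
k\mapsto c(\pi_d(k))+w_d+\xi_d(k)
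\end{equation}
is collapsing.
\end{proposition}

\begin{proof}
Choose all the $\xi_d(k)$ independently and uniformly in $[0,L]$. For a
fixed $c$, the $Q$ functions~(\ref{eq-fd}) are independent, so by
Lemma~\ref{lm-local} the probability that none is collapsing is at most
$2^{-Q}$. By Lemma~\ref{lm-lines} (1), we have
$$
|\Vc(J)|\leq 3L^4\cdot 2mQL^{-5}=6mQ/L.
$$
The number of functions $c$ is therefore at most
$$
L^{6mQ/L}=2^{126\nu^2Q/L}<2^Q,
$$
and the result follows by summing over $c$.
\end{proof}

\section{Windows with common multiples}\label{sec-windows}

We now realize this model in the integers. The only analytic tool is the
following estimate, which is proved in the Appendix.

\begin{proposition}\label{pr-sieve}
There exist absolute constants $C$ and $Y_0$ with the following property.
Let $Y\geq Y_0$ be an integer, and let $\ell_1,\ell_2,\ldots$ be a finite
sequence of primitive linear forms such that $1\leq\ell_i(z)\leq Y^4$ for
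all $i$ and all $z\in[1,Y]$. Then there exists $z\in[1,Y]$ such that
$$
\omega(\ell_i(z))\leq C(\log 2i)^2\quad\text{for all } i.
$$
\end{proposition}

\begin{remark}
For consecutive integers, Lau~\cite{lau} obtains a better bound, with a
single logarithm. What matters for us is that $C$ does not depend on the
forms.
\end{remark}

By~(\ref{eq-logk}), we may assume that $L$ is so large that
\begin{equation}\label{eq-large}
4C(\log K)^2\leq L/2,\qquad\quad
4C(\log k)^2\leq k/2\quad\text{for } k\geq K.
\end{equation}
Let $x$ be large enough in terms of $L$, and put
$$
W=(2KQ)!,\qquad T=L|J|+L/2,\qquad Z=\lfloor x^{1/(4K)}\rfloor,\qquad
Y=\lfloor x^{1/2}\rfloor.
$$
We have $T\leq 3L^5$. We will often use the fact that a prime not dividing
$W$ exceeds $2KQ$.

\subsection{The multipliers}

Fix pairwise disjoint sets $\Pc_{d,k}$, for $d\in D$ and $k\in J$, each
consisting of $L$ primes not dividing $W$. These sets are chosen
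independently of $x$. Let $P_d$ be the product of the primes in
$\bigcup_{k\in J}\Pc_{d,k}$, and let $P=\prod_{d}P_d$.

\begin{lemma}\label{lm-mult}
There exists an integer $t\equiv1\mods{W}$ such that the integers
$$
a_d=t+Wd,\qquad d\in D,
$$
are pairwise coprime and satisfy
$$
Z\leq a_d\leq Z^2,\qquad P_d\mid a_d,\qquad T-L/2\leq\omega(a_d)\leq T.
$$
\end{lemma}

\begin{proof}
By the Chinese Remainder Theorem, there is $t_0\in[Z,2Z]$ with
$t_0\equiv1\mods{W}$ and $t_0\equiv-Wd\mods{P_d}$ for all $d$. We take
$t=t_0+WPz$ with $z\in[1,Z]$. Then $Z\leq a_d\leq Z^2$, since $x$ is
large, and
$$
\frac{a_d}{P_d}=\frac{WP}{P_d}\,z+\frac{t_0+Wd}{P_d}.
$$
This linear form is primitive, because $t_0+Wd$ is congruent to $1$ modulo
$W$, and to $W(d-d')\not\equiv0$ modulo any prime dividing $P_{d'}$ with
$d'\neq d$. By Proposition~\ref{pr-sieve} and~(\ref{eq-large}), we can
choose $z$ so that $\omega(a_d/P_d)\leq C(\log 2Q)^2\leq L/2$ for all $d$.
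Since $\omega(P_d)=T-L/2$, the bounds for $\omega(a_d)$ follow.
\par
Finally, a prime dividing $a_d$ and $a_{d'}$, with $d\neq d'$, divides
$W(d-d')$. It then divides $W$, as $|d-d'|<Q$, and this contradicts
$a_d\equiv1\mods{W}$.
\end{proof}

We fix this value of $t$, put
$$
w_d=T-\omega(a_d)\in[0,L/2],
$$
and fix the functions $\xi_d$ given by Proposition~\ref{pr-offsets}. For
an integer $u$, still to be chosen, and a point $\sigma=(k,s)\in\Zz^2$, we
define
$$
y(\sigma)=u+Ws+kt,\qquad\quad n_d=\frac{u+Wr_d}{a_d}.
$$
Then, for all $d\in D$ and $k\in\Zz$, we have
\begin{equation}\label{eq-share}
y(\pi_d(k))=a_d(n_d+k).
\end{equation}
Thus the product $a_d(n_d+k)$ depends only on the point $\pi_d(k)$.

\subsection{The congruences}

Let $E=[-G,0]$; the orbits will enter the window through $n_d+E$. For
$k\in E\cup J$, we define the \emph{target} of $k$ by
$$
k^+=\begin{cases}
G&\text{if } k\in E,\\
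(j+1)G&\text{if } k=jG+i\text{ with } j\in[1,S],\ i\in[0,2L],
\end{cases}
$$
so that $G-2L\leq k^+-k\leq 2G$. We extend $\xi_d$ by putting $\xi_d(k)=0$
for $k\in E$.
\par
The first set of congruences prescribes the last term
in~(\ref{eq-identity}). For each $d\in D$ and $k\in J$, mark $\xi_d(k)$ of
the primes in $\Pc_{d,k}$. Choose an integer $\gamma_d$ which is congruent
to $-k$ modulo each marked prime of $\Pc_{d,k}$, for all $k\in J$, and
congruent to $-U$ modulo all other primes dividing $a_d$. We require that
\begin{equation}\label{eq-cong1}
u\equiv -Wr_d+a_d\gamma_d\mods{a_d^2}\qquad\text{for all } d\in D.
\end{equation}
Then $n_d$ is an integer and $n_d\equiv\gamma_d\mods{a_d}$. The primes
dividing $a_d$ exceed $2KQ>U+G$, and $E\cup J\subset[-G,U-1]$. Hence, for
$k\in E\cup J$, such a prime divides $n_d+k$ exactly when $k\in J$ and it
is a marked prime of $\Pc_{d,k}$. This gives
\begin{equation}\label{eq-gcd}
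\omega\bigl(\gcd(a_d,n_d+k)\bigr)=\xi_d(k)\qquad\text{for } k\in E\cup J.
\end{equation}
\par
The second set of congruences supplies enough prime factors to reach the
targets. For $\sigma=(k,s)$, let
$$
\phi(\sigma)=\sum_{d\,:\,\pi_d(k)=\sigma}\omega(a_d).
$$
By Lemma~\ref{lm-lines} (2), we have
\begin{equation}\label{eq-phi}
\phi(\sigma)\leq L^6T\leq 3L^{11}.
\end{equation}
For $\sigma=(k,s)\in\Vc(E\cup J)$, we put
\begin{equation}\label{eq-tau}
\tau(\sigma)=k^+-k+T-\phi(\sigma),
\end{equation}
and we put $\tau(\sigma)=0$ for all other $\sigma$. Since $G=L^{12}$, we
have $0\leq\tau(\sigma)\leq 3G$. We attach $\tau(\sigma)$ \emph{auxiliary
primes} to each $\sigma$, all of them distinct and in the range
$Z^3<p\leq Z^4$. As $|\Vc(E\cup J)|\leq 2QG$, at most $6QG^2$ primes are
needed, so this is possible for large $x$. We require that
\begin{equation}\label{eq-cong2}
y(\sigma)\equiv0\mods{p}\qquad\text{whenever $p$ is attached to $\sigma$}.
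\end{equation}
\par
The moduli in~(\ref{eq-cong1}) and~(\ref{eq-cong2}) are pairwise coprime.
These conditions therefore define one residue class of $u$ modulo the
product $A$ of the moduli, and we have
\begin{equation}\label{eq-a}
A\leq Z^{4Q+24QG^2}\leq Z^K\leq x^{1/4},\qquad\quad
\omega(A)\leq QT+6QG^2\leq K/2.
\end{equation}
For $u$ in this class, the integer
$$
g(\sigma)=\gcd(A,y(\sigma))
$$
does not depend on $u$.

\begin{lemma}\label{lm-fixed}
For all $\sigma\in\Vc([-K,U-1])$, we have
$\omega(g(\sigma))=\phi(\sigma)+\tau(\sigma)$.
\end{lemma}

\begin{proof}
Write $\sigma=(k,s)$, and suppose first that $p\mid a_d$.
By~(\ref{eq-share}), we have
$$
y(\sigma)\equiv W(s-r_d-kd)\mods{p}.
$$
Here $p\nmid W$ and $|s-r_d-kd|\leq UQ+KQ<p$. So $p$ divides $y(\sigma)$
if and only if $\sigma=\pi_d(k)$. Since the $a_d$ are pairwise coprime,
their prime factors contribute exactly $\phi(\sigma)$.
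\par
Now let $p$ be an auxiliary prime attached to a point
$\sigma'=(k',s')\neq\sigma$. The difference
$$
y(\sigma)-y(\sigma')=W(s-s')+(k-k')t
$$
is non-zero, because $t\equiv1\mods{W}$ and $|k-k'|<W$. Its absolute value
is $O_L(Z^2)$, and hence less than $p$. So $p\nmid y(\sigma)$, and the
auxiliary primes contribute exactly $\tau(\sigma)$.
\end{proof}

\subsection{The remaining prime factors}

Let $u_0$ be the least member of our residue class with
$u_0\geq(t+WQ)x$, and let $u=u_0+Az$ with $z\in[1,Y]$. Since
$Z\leq t\leq a_d\leq t+WQ$, we have
$$
x\leq n_d\leq\Bigl(1+\frac{WQ}{Z}\Bigr)x+A(Y+1)+WUQ,
$$
and hence, by~(\ref{eq-a}),
\begin{equation}\label{eq-size}
x\leq n_d\leq x+O_L\bigl(x^{1-1/(4K)}\bigr)\qquad\text{for all } d\in D.
\end{equation}
\par
Put $H=\lfloor2\log x\rfloor$, so that $H>K$. For
$\sigma\in\Vc([-H,U-1])$, the quotient
$$
\ell_{\sigma}(z)=y(\sigma)/g(\sigma)
$$
is a primitive linear form in $z$. By~(\ref{eq-share})
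and~(\ref{eq-size}), its values on $[1,Y]$ are positive and at most
$2xZ^2\leq Y^4$. We list these forms in order of decreasing first
coordinate $k$. The index $i$ of the form attached to $(k,s)$ then
satisfies
$$
2i\leq 2Q(U-k)\leq 4Q\max(K,|k|)\leq\max(K,|k|)^2.
$$
By Proposition~\ref{pr-sieve}, we can fix $z$ so that
$\omega(\ell_{\sigma}(z))\leq 4C(\log\max(K,|k|))^2$ for all these
$\sigma=(k,s)$. This fixes $u$ and the integers $n_d$. Define
$$
c(\sigma)=\omega(y(\sigma))-\omega(g(\sigma)).
$$
Then $0\leq c(\sigma)\leq\omega(\ell_{\sigma}(z))$, and~(\ref{eq-large})
gives
\begin{equation}\label{eq-c}
0\leq c(\pi_d(k))\leq
\begin{cases}
L/2&\text{if } -K\leq k<U,\\
|k|/2&\text{if } -H\leq k<-K.
\end{cases}
\end{equation}
Nothing else about the function $c$ will be used.

\section{Coalescence of the orbits}\label{sec-proof}

We first check that none of the intervals $n_d+E$ can be jumped over.

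\begin{lemma}\label{lm-entry}
For every $d\in D$, the orbit of any integer $n$ with $2\leq n\leq n_d$
meets $n_d+E$.
\end{lemma}

\begin{proof}
Orbits are strictly increasing, so it suffices to prove that
$h(n_d+k)\leq n_d$, that is,
$$
\omega(n_d+k)\leq|k|,
$$
whenever $k<-G$ and $n_d+k\geq2$.
\par
If $k<-H$, then $\omega(n_d+k)\leq\log(2x)/\log2\leq2\log x<|k|$.
Otherwise, let $\sigma=\pi_d(k)$. Since $n_d+k$ divides $y(\sigma)$, we
have
$$
\omega(n_d+k)\leq\omega(g(\sigma))+c(\sigma).
$$
If $-H\leq k<-K$, this is at most $K/2+|k|/2\leq|k|$, by~(\ref{eq-a})
and~(\ref{eq-c}). If $-K\leq k<-G$, then $\tau(\sigma)=0$, and by
Lemma~\ref{lm-fixed},~(\ref{eq-phi}) and~(\ref{eq-c}), it is at most
$3L^{11}+L/2\leq G<|k|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-quant}]
Let $d\in D$ and $k\in E\cup J$. By Lemma~\ref{lm-fixed}
and~(\ref{eq-tau}), we have
$$
\omega\bigl(y(\pi_d(k))\bigr)=k^+-k+T+c(\pi_d(k)).
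$$
We insert this in~(\ref{eq-identity}), using~(\ref{eq-share})
and~(\ref{eq-gcd}), and obtain
\begin{equation}\label{eq-jump}
h(n_d+k)=n_d+k^++c(\pi_d(k))+w_d+\xi_d(k).
\end{equation}
\par
By~(\ref{eq-c}), the restriction of $c$ to $\Vc(J)$ takes values in
$[0,L/2]$. This function depends on the $\xi_d$, through the choice of
$u$, but Proposition~\ref{pr-offsets} covers \emph{all} such functions.
Hence there is some $d\in D$ for which
$$
F(k)=c(\pi_d(k))+w_d+\xi_d(k),\qquad k\in J,
$$
is collapsing. Fix this $d$, let $i_0$ be the constant value of
$F_S\circ\cdots\circ F_1$, and put
$$
b=n_d+(S+1)G+i_0.
$$
\par
Let $2\leq n\leq x$. Since $x\leq n_d$, Lemma~\ref{lm-entry} shows that
the orbit of $n$ meets $n_d+E$. By~(\ref{eq-jump}), its next term is
$n_d+G+i$ for some $i\in[0,L]$. For $k\in J$, the same formula reads
$$
h(n_d+jG+i)=n_d+(j+1)G+F_j(i),\qquad j\in[1,S],\ i\in[0,2L].
$$
After $S$ further steps, the orbit therefore reaches $b$.
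\par
Finally, $L$ is an absolute constant, so~(\ref{eq-size}) gives
$x\leq b\leq x+x^{\theta}$ for large $x$, with $\theta=1-1/(5K)$. All the
constants in the argument are effective.
\end{proof}

\begin{remark}
The integer $b$ is not claimed to be a barrier, since we know nothing of
the orbits which start between the layers. The question of the existence
of infinitely many barriers is not answered here.
\end{remark}

\begin{remark}
The proof depends on the last term in~(\ref{eq-identity}), that is, on the
fact that $\omega$ is not completely additive. It does not apply when
prime factors are counted with multiplicity. Nor does it apply to
$n\mapsto n+d(n)$, for which we have no analogue of Lemma~\ref{lm-entry}.
\end{remark}

\section*{Appendix: prime factors of many linear forms}

We prove Proposition~\ref{pr-sieve} with the Brun--Hooley
sieve~\cite{hooley,fh}, removing more residue classes for the smaller
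primes. We give the details because the dimension of the sieve is
unbounded. The notation is independent of that of the previous sections.

\begin{proof}[Proof of Proposition~\ref{pr-sieve}]
(1) By Mertens's theorem, there is an integer $c_0\geq1$ such that
$\sum_{y<p\leq y^4}p^{-1}\leq c_0$ for all $y\geq1$. Fix an integer $r_0$
with $22c_02^{-r_0}\leq1/8$. We divide the primes $p\leq Y^{4^{-r_0}}$
into the blocks
$$
\Pc_r=\{p\,\mid\, Y^{4^{-r-1}}<p\leq Y^{4^{-r}}\},
$$
where $r$ runs over the integers with $r\geq r_0$ and
$4^r\leq\log Y/\log2$. For $p\in\Pc_r$, put $\kappa(p)=\min(2^r,p/2)$, and
let $\Omega_p$ be the set of roots modulo $p$ of the forms $\ell_i$ with
$i\leq\kappa(p)$. The forms are primitive, so $|\Omega_p|\leq\kappa(p)$.
Let $\Sc$ be the set of $z\in[1,Y]$ which avoid all the $\Omega_p$, and
put
$$
V_r=\prod_{p\in\Pc_r}\Bigl(1-\frac{|\Omega_p|}{p}\Bigr),\qquad
V=\prod_rV_r.
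$$
Since $|\Omega_p|\leq p/2$ and $\sum_{p\in\Pc_r}|\Omega_p|/p\leq c_02^r$,
we have
\begin{equation}\label{eq-v}
V_r\geq\exp(-2c_02^r),\qquad V\geq\exp\bigl(-O(\sqrt{\log Y})\bigr).
\end{equation}
\par
(2) We claim that $\Sc$ is non-empty for large $Y$ and that, for $z$
uniformly distributed in $\Sc$, we have
\begin{equation}\label{eq-ap}
\proba(z\equiv a\mods{q})\leq\frac{4\cdot2^{\omega(q)}}{q}
\end{equation}
for every integer $a$ and every squarefree $q\leq Y^{1/2}$.
\par
Let $N_r(z)$ be the number of $p\in\Pc_r$ such that $z$ lies in $\Omega_p$
modulo $p$, and let $\chi_r$ be the indicator function of $N_r=0$. With
$k_r=10c_02^r$, which is even, put
$$
\chi_r^+=\sum_{j=0}^{k_r}(-1)^j\binom{N_r}{j},\qquad
B_r=\binom{N_r}{k_r+1}.
$$
The Bonferroni inequalities give $\chi_r\leq\chi_r^+\leq\chi_r+B_r$, and
by telescoping we get
\begin{equation}\label{eq-bh}
\prod_r\chi_r^+-\sum_rB_r\prod_{r'\neq r}\chi_{r'}^+
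\leq\prod_r\chi_r\leq\prod_r\chi_r^+.
\end{equation}
\par
Write $\expect$ for the mean value of a periodic function on $\Zz$.
Functions attached to different blocks are independent, by the Chinese
Remainder Theorem. We have $\expect(\chi_r)=V_r$ and, by~(\ref{eq-v}),
$$
\expect(B_r)\leq\frac{(c_02^r)^{k_r+1}}{(k_r+1)!}\leq e^{-k_r}
\leq\varepsilon_rV_r,\qquad\text{where }\varepsilon_r=\exp(-8c_02^r).
$$
Thus $V_r\leq\expect(\chi_r^+)\leq(1+\varepsilon_r)V_r$. As
$\sum_r\varepsilon_r\leq1/10$, the left-hand side of~(\ref{eq-bh}) has
mean at least $4V/5$, and the right-hand side has mean at most $6V/5$.
\par
For squarefree $f$, let $I_f$ be the indicator function of those $z$ which
lie in $\Omega_p$ modulo $p$ for all $p\mid f$. This set is a union of at
most $f$ classes modulo $f$. Each product on the two outer sides
of~(\ref{eq-bh}) is a combination, with coefficients $\pm1$, of functions
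$I_f$ for distinct $f$ satisfying
$$
\frac{\log f}{\log Y}\leq\sum_{r\geq r_0}(k_r+1)4^{-r}
\leq22c_02^{-r_0}\leq\frac18.
$$
The sum of such a product over $[1,Y]$ therefore differs from $Y$ times
its mean by at most $Y^{1/4}$. There are $O(\log\log Y)$ products, so
by~(\ref{eq-v}) we obtain $|\Sc|\geq YV/2$ for large $Y$.
\par
To count the $z\in\Sc$ with $z\equiv a\mods{q}$, we replace $\Omega_p$ by
the empty set for $p\mid q$, which multiplies $V$ by at most
$2^{\omega(q)}$, and we sum the upper bound in~(\ref{eq-bh}) over the
progression. Only integers $f$ coprime to $q$ occur now, and each gives at
most $f$ classes modulo $fq$. For large $Y$, the count is thus at most
$$
\frac65\,\frac{2^{\omega(q)}YV}{q}+Y^{1/4}\leq
2\,\frac{2^{\omega(q)}YV}{q},
$$
by~(\ref{eq-v}). This proves~(\ref{eq-ap}).
\par
(3) Say that a block $\Pc_r$ is \emph{relevant} for $i$ if it contains a
prime with $\kappa(p)<i$. In that case either $2^r<i$ or $\Pc_r$ contains
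a prime less than $2i$, so there are $O(\log2i)$ relevant blocks. For
$z\in\Sc$, no prime in any other block divides $\ell_i(z)$.
\par
Let $s_i=\lceil C_1\log2i\rceil$, where $C_1$ is a large absolute
constant. If $4^r\geq2s_i$, a product $q$ of $s_i$ distinct primes of
$\Pc_r$ is at most $Y^{1/2}$, and the condition $q\mid\ell_i(z)$ confines
$z$ to at most one class modulo $q$. By~(\ref{eq-ap}), the probability
that $\ell_i(z)$ has at least $s_i$ prime factors in $\Pc_r$ is at most
$4(2c_0)^{s_i}/s_i!$. If $C_1$ is large enough, the sum of these
probabilities over the blocks relevant for $i$ is at most $1/(2i^2)$.
Since $\sum_i1/(2i^2)<1$, there exists $z\in\Sc$ for which none of these
events occurs, for any $i$.
\par
For this $z$, the blocks with $4^r\geq2s_i$ contain $O(s_i\log2i)$ prime
factors of $\ell_i(z)$ in all. Every other prime factor exceeds either
$Y^{4^{-r_0}}$ or $Y^{1/(8s_i)}$. As $\ell_i(z)\leq Y^4$, there are at
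most $4^{r_0+1}+32s_i$ of those. Hence
$\omega(\ell_i(z))\ll(\log2i)^2$ for all $i$.
\end{proof}

\end{document}
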